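\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Forms and Massey Products on Arrangement Complements]
{Holomorphic Forms and Massey Products on Hyperplane Arrangement Complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the complement of a complex hyperplane arrangement carries a non-zero logarithmic $k$-form, twisted by a unitary character that is non-trivial around every hyperplane. We prove that the arrangement has rank less than $8k$. For real arrangements we obtain the sharp bound $4k$. We also exhibit a real arrangement with a non-vanishing triple Massey product modulo $2$, which answers a question of Matei.
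\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The rational homotopy type of the complement $M$ of a complex hyperplane arrangement is determined by its cohomology ring. Much of the finer topology of $M$ depends on the exceptional rank one local systems, and classes in $H^1(M)$, that have twisted cohomology in low degrees. They govern the homology of abelian covers and the monodromy of the Milnor fiber. They are also the source of the non-vanishing Massey products that Matei~\cite{Ma} found in the $\F_p$-cohomology of monomial arrangements of rank three.

It is natural to ask where such exceptions can occur. Do new ones keep appearing as the rank grows? Do they occur for arrangements with real equations?

In degree one, vanishing cup products over $\C$ come from pencils with three completely reducible members~\cite{FY}. Pereira and Yuzvinsky~\cite{PY} proved that such a pencil involves hyperplanes of rank at most five. The pencil produces holomorphic $1$-forms on abelian covers, and the main result of this paper is a rank bound for forms of every degree. Below, $F^\bullet$ is the Hodge filtration, so that $F^kH^k(M,L)$ is the space of logarithmic $k$-forms with values in $L$.

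\begin{theorem}
\label{th:main}
Let $\A$ be an essential central arrangement in $\C^r$, $r\ge1$, with complement $M$. Let $L$ be a unitary local system of rank one on $M$ whose monodromy around every hyperplane is non-trivial. If $F^kH^k(M,L)\ne0$, then $r<8k$. If moreover $\A$ is defined over $\R$, then $r\le4k$, and this bound is attained for every $k\ge1$.
\end{theorem}

\begin{corollary}
\label{cor:covers}
Let $k\ge 1$.
\begin{enumerate}
\item If a reduced central arrangement has rank at least $8k$, then the monodromy of its Milnor fiber fixes every logarithmic $k$-form on that fiber. For a real arrangement, rank greater than $4k$ suffices.
\item Let $Z$ be a smooth projective model of a finite abelian cover of $\C P^n$ branched along hyperplanes. Every holomorphic $k$-form on $Z$ is a sum of pull-backs of holomorphic forms under dominant rational maps to smooth projective varieties of dimension less than $8k$. For real hyperplanes, $8k$ may be replaced by $4k$.
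\end{enumerate}
\end{corollary}

The usual vanishing theorems, such as that of Cohen, Dimca and Orlik~\cite{CDO}, impose conditions on the monodromy around intersections of hyperplanes. Theorem~\ref{th:main} imposes none, and its bound does not depend on the number of hyperplanes or on the order of $L$. It complements the theorem of Xie, Yu and Zheng~\cite{XYZ}, motivated by a conjecture of Papadima and Suciu~\cite{PS}, which bounds the order of the Milnor monodromy in degree one. The theorem does not cover all of $H^k(M,L)$, and in this form it cannot: see Remark~\ref{rem:spike}.

The proof shows that a non-zero $k$-form is detected on a flat of rank at most $2k$, and then applies a theorem of Sylvester--Gallai type modulo that flat. This plan is borrowed from work on vanishing sums of $k$ products of linear forms, by Dvir and Shpilka~\cite{DS}, Kayal and Saraf~\cite{KS}, and especially Saxena and Seshadhri~\cite{SS}, who obtained a rank bound quadratic in $k$ over $\R$. The Sylvester--Gallai theorem that we need is due to Hansen~\cite{Ha} in the real case. Over $\C$, versions with non-linear bounds are in~\cite{BDWY, DSW}, and we prove a linear one.

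We then turn to Massey products. The examples in~\cite{Ma} have no real equations. The first question raised there, with computational evidence in its favor, is whether Massey products always vanish for real arrangements. For triple products of degree one classes the answer depends on the prime.

\begin{theorem}
\label{th:massey}
There is a real arrangement of $16$ planes in $\C^3$ whose complement has a triple Massey product $\langle\alpha,\alpha,\beta\rangle$ in $H^2(M,\F_2)$ that does not vanish modulo indeterminacy. For odd $p$, all triple Massey products of classes in $H^1(M,\F_p)$ vanish for every real arrangement.
\end{theorem}

The arrangement is the icosidodecahedral one, whose Milnor fiber has $2$-torsion in homology by Yoshinaga~\cite{Yo}. The statement for odd $p$ is an easy instance of the weight arguments of Cirici and Horel~\cite{CH}.

Section~\ref{sec:forms} introduces initial forms along flats and proves the detection result. Section~\ref{sec:flats} contains the Sylvester--Gallai theorem. Theorem~\ref{th:main} and its corollary are proved in Section~\ref{sec:rank}, and Theorem~\ref{th:massey} in Section~\ref{sec:massey}. The last section lists open questions.

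\section{Bounded forms on arrangement complements}
\label{sec:forms}

Let $V$ be the space of linear forms on $\C^r$. We describe an essential arrangement by a finite spanning set $E\subset V$ of non-zero, pairwise non-proportional forms, and write $M(E)$ for its complement. A \emph{flat} is a subspace $X\subset V$ spanned by elements of $E$. Put $E_X=E\cap X$. Let $E/X$ consist of the non-zero images of the elements of $E$ in $V/X$, with one kept from each proportionality class. These are essential arrangements in $X^*$ and $(V/X)^*$.

For a unitary character $\chi$ of $\pi_1(M(E))$, let $\chi(e)$ be its value on a meridian of the hyperplane $e=0$. We give $M(E)$ the Hermitian metric
\[
g_E=\sum_{e\in E}|de/e|^2 .
\]

\begin{definition}
Let $\B^k(E,\chi)$ be the space of multivalued holomorphic $k$-forms on $M(E)$ that have monodromy $\chi$ and whose pointwise norm for $g_E$ is bounded.
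\end{definition}

These are the forms in Theorem~\ref{th:main}. Indeed, $M(E)$ is the product of $\C^*$ with the projective complement. The product of $\C P^1$ with the wonderful model~\cite{DP} is a normal crossings compactification, with boundary $D$, on which the forms $de/e$ generate $\Omega^1(\log D)$. A form with monodromy $\chi$ is a form with values in a unitary local system $L$. The bounded holomorphic sections of $L\otimes\mathcal O$ make up Deligne's extension $\overline L$ with residues in $[0,1)$. Hence $\B^k(E,\chi)=H^0(\Omega^k(\log D)\otimes\overline L)$.

By Timmerscheidt~\cite{Ti}, the Hodge spectral sequence of $\Omega^\bullet(\log D)\otimes\overline L$ degenerates at its first page. Therefore
\begin{equation}
\label{eq:closed}
\text{the forms in $\B^k(E,\chi)$ are closed, and }\ \B^k(E,\chi)=F^kH^k(M(E),L).
\end{equation}

We will repeatedly use the following form of Liouville's theorem.

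\begin{lemma}
\label{lem:liouville}
A bounded holomorphic function with unitary monodromy, on $M(E)$ or on the complement of a finite set in $\C$, is constant. In particular, it is zero if its monodromy is non-trivial. Every form in $\B^k(E,\chi)$ is invariant under dilations.
\end{lemma}

\begin{proof}
The modulus of the function is single-valued, bounded and plurisubharmonic. It extends to the affine space, so it is constant, and then so is the function. Dilations are isometries of $g_E$. Thus, at a fixed point, the pull-back of a bounded form under dilation by $\exp(t)$ is a bounded entire function of $t$.
\end{proof}

\subsection{Initial forms}
Let $\X=(X_1\subset\dots\subset X_m)$ be a chain of flats, and put $X_0=0$ and $X_{m+1}=V$. Choose a complement to $X_{i-1}$ in $X_i$ for each $i$. This splits a point of $\C^r$ as $w=(w_1,\dots,w_{m+1})$, with $w_i\in(X_i/X_{i-1})^*$. Define
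\[
\phi_s(w)=(s_1\cdots s_m w_1,\ s_2\cdots s_m w_2,\ \dots,\ s_mw_m,\ w_{m+1}),
\qquad
M_\X=\prod_{i=1}^{m+1}M(E_{X_i}/X_{i-1}).
\]
If $e\in E$ lies in $X_i\setminus X_{i-1}$ and has image $\bar e$ in $X_i/X_{i-1}$, then
\begin{equation}
\label{eq:monomial}
e(\phi_s(w))=s_i\cdots s_m\,\big(\bar e(w_i)+O(|s|)\big).
\end{equation}
So $\phi_s$ maps any compact subset of $M_\X$ into $M(E)$ once the $s_i$ are small and non-zero. As $s\to0$, the metrics $\phi_s^*g_E$ converge to a metric on $M_\X$ that is comparable with the product metric.

Let $\omega\in\B^k(E,\chi)$. For $w$ in a small ball of $M_\X$, the coefficients of $\phi_s^*\omega$ are bounded holomorphic functions of $(s,w)$, with unitary monodromy around each divisor $s_i=0$. It follows that
\begin{equation}
\label{eq:expansion}
\phi_s^*\omega=s_1^{a(X_1)}\cdots s_m^{a(X_m)}\,h(s,w),
\end{equation}
where $h$ is holomorphic across the divisors $s_i=0$, and $a(X)\in[0,1)$ is defined by $\exp(2\pi i\,a(X))=\prod_{e\in E_X}\chi(e)$.

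We define $\ini_\X\omega$ to be the limit of $\phi_s^*\omega$ as $s\to0$ through positive values. It is a bounded form on $M_\X$ with unitary monodromy. Its monodromy around $e\in E_{X_1}$ is $\chi(e)$. Up to the choice of a branch it does not depend on the complements, since for another choice $\phi_s'$ the maps $\phi_s^{-1}\phi_s'$ tend to the identity of $M_\X$. As in Lemma~\ref{lem:liouville}, it is invariant under dilations of each factor of $M_\X$.

By~\eqref{eq:expansion}, the limits $s_i\to0$ may be taken in any order. So for flats $X\subset Y$ we have
\begin{equation}
\label{eq:order}
\ini_{(X,Y)}\omega=\ini_X(\ini_Y\omega)=\ini_{Y/X}(\ini_X\omega).
\end{equation}
Here the outer operations act on the factors $M(E_Y)$ and $M(E/X)$ respectively. They preserve the degree along the other factor.

The form $\ini_X\omega$ lives on $M(E_X)\times M(E/X)$, and it has components of bidegrees $(j,k-j)$. Inserting tangent vectors at a point of one factor into such a component gives a bounded form on the other factor. We call the result a \emph{slice} of the component. A non-zero component has non-zero slices on both factors. Note that $\ini_V\omega=\omega$.

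\subsection{Detection on a small flat}
The next lemma is a Lefschetz theorem. Its proof uses closedness in the manner of Castelnuovo, de Franchis and Bogomolov.

\begin{lemma}
\label{lem:lefschetz}
Let $0\ne\omega\in\B^k(E,\chi)$ and $e\in E$. If $\ini_X\omega=0$ for all flats $X\ne V$ containing $e$, then $r\le k+1$.
\end{lemma}

\begin{proof}
Choose $\epsilon\in(0,1)$ smaller than all the positive numbers $a(X)$. We claim that $(f/e)^\epsilon\omega$ is bounded for each $f\in E$. It suffices to show that every sequence in $M(E)$ has a subsequence along which this form is bounded.

Pass to a subsequence along which the absolute values of all ratios of elements of $E$ converge in $[0,\infty]$. The elements of $E$ then fall into orders of magnitude $\tau_1\ll\dots\ll\tau_{m+1}$. By dilation invariance we may assume $\tau_{m+1}=1$. Let $X_i$ be spanned by the elements that are $O(\tau_i)$, and put $s_i=\tau_i/\tau_{i+1}$. Along a further subsequence, our points are $\phi_s(w)$ with $s\to0$ and $w$ converging in $M_\X$.

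Suppose that $e\in X_i$, with $i\le m$. Either $a(X_i)>\epsilon$, or $a(X_i)=0$. In the second case, $\ini_{X_i}\omega=0$ shows that $s_i$ divides $h$ in~\eqref{eq:expansion}. Together with~\eqref{eq:monomial}, this gives
\[
|\omega|=O\Big(\prod_{i:\,e\in X_i}s_i^{\epsilon}\Big),\qquad
|f/e|=O\Big(\prod_{i:\,e\in X_i}s_i^{-1}\Big),
\]
which proves the claim.

The form $(f/e)^\epsilon\omega$ again has unitary monodromy. By~\eqref{eq:closed}, both it and $\omega$ are closed. Hence $d\log(f/e)\wedge\omega=0$ for all $f\in E$. The forms $d\log(f/e)$ span a space of dimension $r-1$ at every point, so $k\ge r-1$.
\end{proof}

\begin{proposition}
\label{prop:detect}
Let $\chi$ be any unitary character, and let $0\ne\omega\in\B^k(E,\chi)$. There is a flat $K$ with $\dim K\le2k$ such that the $(k,0)$-component of $\ini_K\omega$ is non-zero.
\end{proposition}

\begin{proof}
We use induction on $k$. If $k=0$, take $K=0$. Let $k\ge1$. We first find an integer $j\ge1$ and a flat $X$, with $\dim X\le2j$, such that the $(j,k-j)$-component of $\ini_X\omega$ is non-zero.

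Suppose that $\chi$ is trivial. A holomorphic $k$-form on $\C^r$ that is invariant under dilations is zero, so $\omega$ has a pole along some hyperplane $e=0$. Since $\omega$ is bounded, the pole is logarithmic, and its residue is non-zero. We take $X=\C e$ and $j=1$.

Otherwise, choose $e$ with $\chi(e)\ne1$. Let $X$ be minimal among the flats containing $e$ for which $\ini_X\omega\ne0$. Choose a non-zero component of $\ini_X\omega$, of bidegree $(j,k-j)$, and a non-zero slice $\eta$ of it on $M(E_X)$. Lemma~\ref{lem:liouville} gives $j\ge1$. By minimality and~\eqref{eq:order}, we have $\ini_{X'}\eta=0$ for all flats $X'\subsetneq X$ containing $e$. Lemma~\ref{lem:lefschetz} then gives $\dim X\le j+1\le2j$.

In either case, apply the induction hypothesis to a non-zero slice of the same component on $M(E/X)$. It yields a flat $K\supset X$, with $\dim K/X\le2(k-j)$, for which the $(j,k-j,0)$-component of $\ini_{(X,K)}\omega$ is non-zero. By~\eqref{eq:order}, the $(k,0)$-component of $\ini_K\omega$ is non-zero.
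\end{proof}

\section{Independent flats}
\label{sec:flats}

A flat $X$ is \emph{independent} if $E_X$ is a basis of $X$. Geometrically, this means that the arrangement has normal crossings at a general point of the corresponding stratum.

\begin{theorem}
\label{th:flats}
Let $k\ge1$. If $r\ge6k$, then $E$ has an independent flat of dimension $k+1$. If $E$ is real, then $r\ge2k+1$ suffices.
\end{theorem}

The real case is classical. Hansen's theorem~\cite{Ha} states that a real configuration of rank $r\ge2$ has a flat of dimension $r-1$ in which all elements but one lie in a subspace of dimension $r-2$. Apply induction to that subspace, and then adjoin the remaining element.

In the complex case we study a random basis. We need one result from the Hodge theory of matroids~\cite{AOV, BH}: for a matroid of rank at least two, the Hessian of the basis generating polynomial at $(1,\dots,1)$ has exactly one positive eigenvalue. We combine it with the isotropic scaling of Barthe and Forster~\cite{Ba, Fo}. Scaling arguments were applied to Sylvester--Gallai problems in~\cite{BDWY, DSW}.

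Consider a finite family of non-zero vectors, some of which may be proportional. Call a member \emph{single} if no other member is proportional to it. Call an ordered pair of distinct single members \emph{crowded} if their span contains a third member.

\begin{lemma}
\label{lem:crowded}
Suppose that the family spans a complex space of dimension $\rho\ge2$. Let $B$ be a uniformly random basis chosen from it, and let $\mu$ be the expected number of single members of $B$. Then the expected number of crowded pairs in $B$ is at most $(\rho+11\mu)/3$.
\end{lemma}

\begin{proof}
Let $p_e$ be the probability that $e\in B$. For $e\ne f$, let $q_{ef}$ be the probability that $e,f\in B$, and put $q_{ee}=0$. The matrix $(q_{ef})$ is a positive multiple of the Hessian above. Moreover $\sum_fq_{ef}=(\rho-1)p_e$ and $\sum_ep_e=\rho$. The reverse Cauchy--Schwarz inequality therefore gives, for all real $x_e$,
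\begin{equation}
\label{eq:lorentz}
\sum_{e,f}q_{ef}x_ex_f\le\frac{\rho-1}{\rho}\Big(\sum_ep_ex_e\Big)^2\le\Big(\sum_ep_ex_e\Big)^2 .
\end{equation}

Given a Hermitian inner product $h$, let $P_e$ be the orthogonal projection onto $\C e$, and put $T=\sum_ep_eP_e$. We can make $T$ arbitrarily close to the identity. To see this, consider the function
\[
h\longmapsto\sum_ep_e\log h(e,e)-\log\det h
\]
on the symmetric space of inner products. It is bounded below, by Hadamard's inequality averaged over $B$. Its gradient is $T-I$. A smooth function that is bounded below on a complete Riemannian manifold has points with arbitrarily small gradient.

Put $\theta=1/\sqrt{12}$. Let $c_e=1$ if $e$ is single, and $c_e=\theta$ otherwise. Let $S$ be the sum of $p_eP_e$ over the single members, so that $0\le S\le T$ and $\tr S=\mu$. Apply~\eqref{eq:lorentz} to the coordinates of $c_eP_e$ in an orthonormal basis of the Hermitian matrices, and add the results:
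\begin{equation}
\label{eq:frame}
\sum_{e,f}q_{ef}\,c_ec_f\tr(P_eP_f)\le\tr\big(\theta T+(1-\theta)S\big)^2 .
\end{equation}
When $T=I$, the right side is at most $\theta^2\rho+(1-\theta^2)\mu=(\rho+11\mu)/12$. In general the same bound holds up to an error that tends to zero with $T-I$.

All terms on the left of~\eqref{eq:frame} are non-negative. Let $\Pi$ be a $2$-dimensional subspace spanned by a crowded pair, and let $m\ge2$ be the number of single members in $\Pi$. The probability $q_{ef}$ takes the same value $q_\Pi$ on all pairs spanning $\Pi$. We use the inequality $\tr A^2\ge(\tr A)^2/2$ for Hermitian operators $A$ of rank at most two.

If $m\ge3$, let $A$ be the sum of the $m$ projections. The pairs of single members in $\Pi$ then contribute at least $q_\Pi(m^2/2-m)\ge q_\Pi\, m(m-1)/4$. If $m=2$, let $A=P_e+P_f+\theta P_g$, where $e,f$ are the single members and $g$ is a third member in $\Pi$. The pairs among $e,f,g$ contribute at least $q_\Pi(2\theta-\theta^2/2)\ge q_\Pi/2$.

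In both cases the pairs spanning $\Pi$ contribute at least a quarter of $q_\Pi\, m(m-1)$, which is the expected number of crowded pairs of $B$ in $\Pi$. Sum over $\Pi$, and let $T$ tend to $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:flats} in the complex case]
Let $n_t$ be the number of tuples $(B;e_1,\dots,e_t)$ in which $B\subset E$ is a basis and $e_1,\dots,e_t$ are distinct elements of $B$ spanning an independent flat. When $n_t>0$, put $\mu_t=n_{t+1}/n_t$. Then $\mu_0=r$, and we must show that $\mu_0,\dots,\mu_k$ are positive.

Let $t<k$, and suppose that $\mu_0,\dots,\mu_t$ are positive. Choose one of the $n_t$ tuples uniformly at random, and let $X$ be the span of the $e_i$. Conditionally on the $e_i$, the rest of $B$ is a uniformly random basis of $V/X$, chosen from the family of images of $E\setminus X$.

An element of $B\setminus X$ extends the tuple by one step exactly when it is single in this family. An ordered pair extends it by two steps exactly when both elements are single and the pair is not crowded. If $\sigma$ denotes the number of single elements in $B\setminus X$, then $\sigma$ has mean $\mu_t$. So $\sigma(\sigma-1)$ has mean at least $\mu_t^2-\mu_t$. Lemma~\ref{lem:crowded} now gives
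\[
\mu_t\mu_{t+1}=\frac{n_{t+2}}{n_t}\ge\mu_t^2-\mu_t-\frac{r+11\mu_t}{3},
\qquad\text{that is,}\qquad
\mu_t-\mu_{t+1}\le\frac{14\mu_t+r}{3\mu_t}.
\]

The function $\Psi(x)=\int_0^x\frac{3u}{14u+r}\,du$ is convex for $x\ge0$. Hence
\[
\Psi(\mu_t)-\Psi(\mu_{t+1})\le\Psi'(\mu_t)(\mu_t-\mu_{t+1})\le1 .
\]
Since $\Psi(r)=\big(\frac3{14}-\frac{3\log15}{196}\big)r>r/6\ge k$, we get $\Psi(\mu_{t+1})>k-(t+1)\ge0$. Thus $\mu_{t+1}>0$, which completes the induction.
\end{proof}

\section{The rank bound}
\label{sec:rank}

\subsection{Proof of the main result}
Independent flats enter through the following vanishing statement.

\begin{lemma}
\label{lem:vanish}
Suppose that $\chi(e)\ne1$ for all $e\in E$. Let $K$ be a flat such that $E/K$ is a basis of $V/K$, with $n$ elements. Then $\B^k(E,\chi)=0$ for $k<n$.
\end{lemma}

\begin{proof}
Choose coordinates $(y,z)$ such that the $y_l$ form a basis of $K$ and $z_1,\dots,z_n$ lift $E/K$. Up to scalars, the elements of $E\setminus K$ are the forms $z_i-b(y)$, where $b$ runs over a non-empty finite set $R_i\subset K$ for each $i$.

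Suppose that $\omega=\sum\omega_{IJ}\,dy_I\wedge dz_J$ is a non-zero element of $\B^k(E,\chi)$. Choose a non-zero coefficient $\omega_{IJ}$ with $|J|$ maximal. Since $|J|\le k<n$, there is an index $i\notin J$. The coefficient $\omega_{IJ}$ is the value of $\omega$ on the vectors $\partial/\partial y_l$ for $l\in I$, and $\partial/\partial z_j$ for $j\in J$. By the maximality of $|J|$, this value does not change if we add multiples of $\partial/\partial z_i$ to the vectors $\partial/\partial y_l$.

Fix general values of $y$ and of the $z_j$ with $j\ne i$, and regard $\omega_{IJ}$ as a function of $z_i$. Its singular points $b(y)$, for $b\in R_i$, are distinct. As $z_i\to\infty$, the vectors above have bounded length for $g_E$. As $z_i\to b(y)$, the same is true after we replace each $\partial/\partial y_l$ by
\[
\frac{\partial}{\partial y_l}+\frac{\partial b}{\partial y_l}\,\frac{\partial}{\partial z_i},
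\]
which annihilates $z_i-b$. So $\omega_{IJ}$ is a bounded function of $z_i$. Its monodromy around $b(y)$ is non-trivial, and it vanishes by Lemma~\ref{lem:liouville}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By~\eqref{eq:closed}, there is a non-zero $\omega\in\B^k(E,\chi)$, where $\chi(e)\ne1$ for all $e$. Lemma~\ref{lem:liouville} gives $k\ge1$. Let $K$ be the flat given by Proposition~\ref{prop:detect}, and let $\xi\ne0$ be the $(k,0)$-component of $\ini_K\omega$. The slices of $\xi$ on $M(E/K)$ are bounded functions, so they are constant. Thus $\xi$ does not depend on the point of $M(E/K)$.

Suppose that $r\ge8k$, or that $E$ is real and $r>4k$. Then $E/K$ has rank at least $6k$, or it is real of rank at least $2k+1$. By Theorem~\ref{th:flats}, there is a flat $Y\supset K$ such that $Y/K$ is an independent flat of $E/K$ of dimension $k+1$.

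Since $\xi$ is constant along $M(E/K)$, the operation $\ini_{Y/K}$ does not change it. So the $(k,0,0)$-component of $\ini_{(K,Y)}\omega$ is non-zero. By~\eqref{eq:order}, the $(k,0)$-component of $\ini_Y\omega$ is non-zero as well. It has a slice that is a non-zero bounded $k$-form on $M(E_Y)$, with non-trivial monodromy around every hyperplane. This contradicts Lemma~\ref{lem:vanish}, applied to $E_Y$ and $K$.

It remains to attain the bound $4k$. The reflection arrangement of type $D_4$ is defined by the product of
\[
Q_1=(x_1^2-x_2^2)(x_3^2-x_4^2),\quad
Q_2=(x_1^2-x_3^2)(x_4^2-x_2^2),\quad
Q_3=(x_1^2-x_4^2)(x_2^2-x_3^2).
\]
These satisfy $Q_1+Q_2+Q_3=0$, which is one of the pencils of~\cite{PY}. Put $t=-Q_1/Q_3$, so that $1-t=-Q_2/Q_3$. The form $(t(1-t))^{-2/3}dt$ is bounded for the metric $|d\log t|^2+|d\log(1-t)|^2$, and hence for $g_E$. Its monodromy around each hyperplane is $\exp(2\pi i/3)$. The product of $k$ copies of this arrangement is real of rank $4k$, and it carries the exterior product of $k$ such forms.
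\end{proof}

\subsection{Milnor fibers and abelian covers}

\begin{proof}[Proof of Corollary~\ref{cor:covers}]
(1) We may assume that the arrangement is essential. The Milnor fiber is a cyclic cover of the projective complement. A logarithmic $k$-form on it with eigenvalue $\zeta\ne1$ is a logarithmic form on the projective complement, with values in a unitary local system. Its monodromy around every hyperplane is $\zeta^{\pm1}$. Pull it back to $M$ and apply Theorem~\ref{th:main}.

(2) Decompose the form into eigenforms for the covering group. An eigenform with character $\chi$ descends to a holomorphic form on a smooth projective model $Z_\chi$ of the cyclic cover defined by $\chi$. If the eigenform is non-zero, then $\chi$ is non-trivial, since $\C P^n$ has no holomorphic $k$-forms.

The cover $Z_\chi$ is branched only along the hyperplanes with $\chi(e)\ne1$. Let $r$ be their rank. Then $Z_\chi$ is birational to $Z'\times\C P^{n+1-r}$, where $Z'$ is a smooth projective model of the corresponding cover of $\C P^{r-1}$. The form comes from $Z'$, and Theorem~\ref{th:main} bounds $r$.
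\end{proof}

For example, in rank at least $16$, the eigenspaces with $\zeta\ne1$ in the second cohomology of the Milnor fiber are of pure type $(1,1)$. Classes of this type do occur in every rank.

\begin{remark}
\label{rem:spike}
Let $U\subset\C P^m$, $m\ge2$, be the complement of the arrangement $\prod_{i=1}^mz_i(z_i-z_0)=0$. Let $L$ have monodromy $-1$ around each hyperplane. The defining polynomial restricts to a square on $z_0=0$, so $L$ is trivial on $T=U\cap\{z_0=0\}$. On the other hand $U\setminus T=(\C\setminus\{0,1\})^m$, so $H^1(U\setminus T,L)=0$ by the K\"unneth formula. The Gysin map $\C=H^0(T,L)\to H^2(U,L)$ is therefore injective. Thus $F^kH^k$ cannot be replaced by $H^k$ in Theorem~\ref{th:main}.
\end{remark}

\section{Triple Massey products}
\label{sec:massey}

Let $G=\pi_1(M)$, and let $\alpha,\beta,\gamma\in H^1(M,\F_p)$ satisfy $\alpha\cup\beta=\beta\cup\gamma=0$. Since $H^2(G,\F_p)$ injects into $H^2(M,\F_p)$, we may compute with cochains on $G$. The product $\langle\alpha,\beta,\gamma\rangle$ is the set of classes of the cocycles $\alpha\cup y+x\cup\gamma$, where $dx=\alpha\cup\beta$ and $dy=\beta\cup\gamma$. It is a coset of $\alpha\cup H^1+H^1\cup\gamma$, and it \emph{vanishes} if it contains zero.

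\subsection{The icosidodecahedral arrangement}
Let $\varphi=(1+\sqrt5)/2$. Let $\A_6$ consist of the six planes whose normal vectors are the cyclic permutations of $(0,\pm1,\varphi)$. Let $\A_{10}$ consist of the ten planes whose normal vectors are $(1,\pm1,\pm1)$ and the cyclic permutations of $(0,\pm\varphi,\varphi^{-1})$. These normals are the $5$-fold and the $3$-fold axes of a regular icosahedron. Let $M\subset\C^3$ be the complement of $\A_6\cup\A_{10}$.

Each of the $15$ mirrors of the icosahedron contains exactly two axes of each kind. This accounts for all $60$ pairs of axes of different kinds. Hence every line that lies on a plane of each family lies on exactly two planes of each family. We call these lines \emph{mixed}.

Let $\alpha\in H^1(M,\F_2)$ take the value $1$ on the meridians of $\A_{10}$ and $0$ on those of $\A_6$. Let $\beta$ take the opposite values. By Brieskorn's decomposition~\cite{OT}, the class $\alpha\cup\beta$ can be computed separately at each intersection line, and only mixed lines can contribute. At a mixed line, let $u_1,u_2$ and $u_3,u_4$ be the standard generators for the planes of the two families. The Orlik--Solomon relations give
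\[
(u_1+u_2)u_3=u_1u_2=(u_1+u_2)u_4
\]
modulo $2$. So $\alpha\cup\beta=0$. Also $\alpha\cup\alpha=0$, so the product $\langle\alpha,\alpha,\beta\rangle$ is defined.

\subsection{A non-vanishing product}
We detect this product by a linking number, of the kind introduced by Artal Bartolo, Florens and Guerville-Ball\'e~\cite{AFG}.

\begin{proof}[Proof of Theorem~\ref{th:massey}]
Suppose that $\alpha\cup y+x\cup\beta$ is a coboundary, where $dx=\alpha\cup\alpha$ and $dy=\alpha\cup\beta$. Call $g\in G$ \emph{admissible} if $\alpha(g)=1$ and $\beta(g)=0$. All meridians of $\A_{10}$ are admissible.

If $g$ and $h$ commute, then a coboundary takes the same value on $(g,h)$ and on $(h,g)$. Therefore
\begin{equation}
\label{eq:commute}
y(g)=y(h)\quad\text{for commuting admissible $g,h$.}
\end{equation}
The equation $dy=\alpha\cup\beta$ reads $y(gh)=y(g)+y(h)+\alpha(g)\beta(h)$. Applying it to both sides of $(\lambda g\lambda^{-1})\lambda=\lambda g$, we find
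\begin{equation}
\label{eq:conj}
y(\lambda g\lambda^{-1})=y(g)+\beta(\lambda)\quad\text{for admissible $g$ and all $\lambda\in G$.}
\end{equation}

Consider the spherical triangle in $\R^3$ with vertices $(1,1,0)$, $(0,1,1)$ and $(1,0,1)$. Its sides are arcs of $60^\circ$. They lie on the planes $H_1,H_2,H_3\in\A_{10}$ with normals $(1,-1,1)$, $(1,1,-1)$ and $(1,-1,-1)$. The list of normals shows that each vertex lies on only two planes of the arrangement.

The six planes of $\A_6$ meet $H_i$ in three mixed lines. These lines are permuted by the rotation of order three about the normal of $H_i$. They therefore cut the great circle of $H_i$ in six points spaced $60^\circ$ apart, and each side of the triangle contains exactly one of these points. If a side meets any other plane of the arrangement at an interior point, we treat that point in the same way in what follows.

Go around the triangle, bypassing each of these interior points by a small semicircle in the complex plane $H_i$. Let $P$ be the product of the six forms defining $\A_6$. Along the real arcs, $P$ is real and non-zero. At each of the three mixed points, its restriction to the side has a double zero. Its argument thus changes by $\pm2\pi$ along each of these three semicircles, and does not change along any other. So the winding number of $P$ along the path is odd. Push the path slightly off the planes $H_i$. We obtain a loop $\lambda$ in $M$ with $\beta(\lambda)=1$.

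Base $\lambda$ near the first side, and let $m_1$ be the meridian of $H_1$ there. Let $m_2$, $m_3$ and $m_4$ be the meridians of $H_2$, $H_3$ and again $H_1$ that we reach by following $\lambda$. Then $m_4=\lambda m_1\lambda^{-1}$. A meridian of $H_i$ slides along the modified side, and the local fundamental group at each vertex is abelian. So $m_i$ commutes with $m_{i+1}$ for $i=1,2,3$. Now~\eqref{eq:commute} gives $y(m_4)=y(m_1)$, while~\eqref{eq:conj} gives $y(m_4)=y(m_1)+1$. This contradiction shows that $\langle\alpha,\alpha,\beta\rangle$ does not vanish.

Finally, let $M$ be the complement of any real arrangement, and let $p$ be odd. Complex conjugation acts by $-1$ on $H^1(M,\F_p)$. It acts by $+1$ on $H^2(M,\F_p)$, which is spanned by cup products. By naturality, every triple product satisfies
\[
\langle\alpha,\beta,\gamma\rangle=\langle-\alpha,-\beta,-\gamma\rangle=-\langle\alpha,\beta,\gamma\rangle .
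\]
Since $p$ is odd, this coset contains zero.
\end{proof}

\section{Further questions}
\label{sec:quest}

The following points are not settled here.

\begin{enumerate}
\item Over $\C$, the best constant in Theorem~\ref{th:main} lies between $4$ and $8$. Is it $4$?
\item Suppose only that $H^k(M,L)\ne0$, for a rank one local system $L$ over any field. Is $L$ trivial on a non-empty linear section of $M$ of codimension $O(k)$, as in Remark~\ref{rem:spike}?
\item The arrangement of Theorem~\ref{th:massey} is defined over $\Q(\sqrt5)$. Is there one defined over $\Q$ with a non-vanishing triple product of degree one classes modulo $2$?
\end{enumerate}

\end{document}
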